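\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{mythm}{Theorem}
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}

\def\lra{\longrightarrow}
\def\al{\alpha}
\def\si{\sigma}
\def\De{\Delta}
\def\Ga{\Gamma}
\def\Om{\Omega}
\def\C{\mathbb C}
\def\F{\mathcal F}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cQ{\mathcal Q}
\def\cX{\mathcal X}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Fr{\textnormal{Fr}}
\def\ch{\textnormal{ch}}
\def\mult{\textnormal{mult}}
\def\tnd{\textnormal{d}}

\begin{document}

\title{Degree Bounds and Weak Bounded Negativity for\\
Algebraic Surfaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
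We bound the degree of a negative curve on a surface of general type in large characteristic
linearly in its geometric genus, unless the surface is a reduction of a quotient of the bidisk.
This carries weak bounded negativity and the Lu-Miyaoka finiteness theorem over to large
characteristic, outside a class of surfaces in which they are known to fail.
In every characteristic, we show that the very negative curves on any surface descend along
inseparable quotient maps defined by foliations with boundedly many singular points.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

The self-intersection of a curve on a complex projective surface~$X$ is bounded below in terms
of~$X$ and the geometric genus of the curve.
This property is known as \textsf{weak bounded negativity}.
It fails in positive characteristic.
For example, if $C$ is a curve of genus $g\ge2$ defined over~$\mathbb F_q$,
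then the graph of the $m$-th power of its Frobenius is a smooth genus~$g$ curve in $C\times C$
with self-intersection $q^m(2-2g)$; see \cite[Exercise~V.1.10]{Har} and~\cite{B13}.
This leaves the problem of finding the surfaces on which the property can fail.
We show that the only such surfaces of general type in large characteristic are reductions of
quotients of the bidisk; see Theorems~\ref{large_thm} and~\ref{red_thm}.
We also show that inseparable maps are involved in every failure, on any surface and in
any characteristic; see Theorem~\ref{desc_thm}.

Weak bounded negativity over~$\C$ is conjectured in~\cite{B12}, where it is verified for surfaces of
non-negative Kodaira dimension, and is proved in general in~\cite{Hao}.
More is known for complex surfaces of general type.
By~\cite{LM}, such a surface contains only finitely many smooth rational and elliptic curves.
By~\cite{Mi}, the canonical degree of a curve of non-positive self-intersection
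is bounded linearly in its geometric genus.
These results rest on logarithmic and orbifold versions of the Bogomolov-Miyaoka-Yau inequality.
A logarithmic version in characteristic~$p$ is obtained in~\cite{La} for pairs that lift modulo~$p^2$;
it requires the curve to lift along with the surface.
In the opposite direction, blowups of~$\P^2$ in characteristic~$p$ with smooth rational curves
of arbitrarily negative self-intersection are constructed in~\cite{CvD}.

In this paper, a \textsf{surface} is smooth, connected, and projective over an algebraically closed field,
and a \textsf{curve} is reduced and irreducible.
We write $g(\Ga)$ and $p_a(\Ga)$ for the geometric and arithmetic genus of a curve~$\Ga$.
A complex surface is a \textsf{bidisk surface} if it is birational either
\begin{enumerate}[label=$\bullet$,leftmargin=*,topsep=0pt]
\item to the quotient of a product of two curves of genus at least~2 by a diagonal action of a finite group, or
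\item to the Baily-Borel compactification of $(\mathbb H\times\mathbb H)/\Lambda$, where
$\mathbb H$ is the upper half-plane and $\Lambda\subset\textnormal{PSL}_2(\R)^2$
is an irreducible lattice, possibly cocompact.
\end{enumerate}
A \textsf{bidisk family} is a smooth projective family of surfaces over an integral scheme~$Q$
of finite type over~$\Z$ such that the function field of~$Q$ has characteristic~0 and the generic
fiber becomes a bidisk surface under every embedding of this field into~$\C$.

Our main theorem, Theorem~\ref{main_thm} in Section~\ref{main_sec},
attaches a foliation with explicitly bounded invariants to each curve that is too negative or of too large
a degree for its genus.
Its consequences, Theorems~\ref{large_thm}-\ref{desc_thm} below, are deduced in Section~\ref{appl_subs}.
The first two concern the following bounds on the curves~$\Ga$ in a polarized surface:
\begin{equation}\label{bounds_e}
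\begin{gathered}
\Ga^2\ge-C\big(g(\Ga)+1\big), \qquad \deg\Ga\le C\big(p_a(\Ga)+1\big),\\
\deg\Ga\le C\big(g(\Ga)+1\big)\quad\hbox{if}~~\Ga^2\le0.
\end{gathered}
\end{equation}

\begin{mythm}\label{large_thm}
For every $e\in\Z^+$, there exist $C,p_0\in\Z^+$ and finitely many bidisk families with the following property.
Suppose $X\subset\P^N$ is a surface of general type and of degree at most~$e$ in characteristic $p>p_0$.
If $X$ is not a geometric fiber of one of these families, then every curve $\Ga\subset X$
satisfies~\eqref{bounds_e}.
In this case, $X$ contains only finitely many smooth rational and elliptic curves and only finitely
many curves of negative self-intersection in each geometric genus.
\end{mythm}

The surface~$X$ need not be minimal, and the singularities of~$\Ga$ are arbitrary.
If $K_X$ is ample, then $5K_X$ is very ample by~\cite{Ek}, and so $C$ and~$p_0$ can be taken to depend only on~$K_X^2$.

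\begin{mythm}\label{red_thm}
Let $R\subset\C$ be a finitely generated subring and $\cX$ be a smooth projective polarized scheme over~$R$.
If $\cX_{\C}$ is a surface of general type and is not a bidisk surface, then there exist
$C\in\Z^+$ and $f\in R-\{0\}$ such that \eqref{bounds_e} holds for every curve in every
geometric fiber of~$\cX$ of positive characteristic over $\textnormal{Spec}\,R[1/f]$.
\end{mythm}

Neither kind of bidisk surface can be dropped from these statements.
The Frobenius graphs violate all three bounds in~\eqref{bounds_e} on the square of any curve of genus at least~2
over a finite field.
By~\cite{BG}, the reduction of a Hilbert modular surface at an inert prime~$p$ contains
smooth rational curves of self-intersection~$-2p$, so that no constant~$C$ serves for all~$p$.
These examples also show that Theorems~\ref{large_thm} and~\ref{red_thm}
do not follow from their complex counterparts by spreading out.
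Spreading out controls the curves of a given degree for all sufficiently large~$p$,
whereas the theorems control the curves of all degrees for each fixed large~$p$.

A \textsf{foliation} on a surface~$X$ is a saturated rank~1 subsheaf $\F\subset T_X$.
It is invertible and fits into an exact sequence
\begin{equation}\label{fol_e}
0\lra\F=\cO_X(-K_{\F})\lra T_X\lra \mathcal I_Z(K_{\F}-K_X)\lra0
\end{equation}
for some divisor~$K_{\F}$ and finite subscheme $Z\subset X$.
We denote the length of~$Z$, i.e.~the number of \textsf{singular points} of~$\F$
counted with multiplicity, by~$z(\F)$.
A curve~$\Ga$ is \textsf{tangent} to~$\F$ if $\F$ spans the tangent line of~$\Ga$ at its general point.
In characteristic~$p$, a foliation is \textsf{$p$-closed} if it is preserved by the $p$-th power map on vector fields.
It then defines a purely inseparable degree~$p$ morphism $X\lra X/\F$ onto a normal projective variety.

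\begin{mythm}\label{desc_thm}
For every surface~$X$ in characteristic $p>0$, there exists $C_X\in\Z^+$ with the following property.
Every curve $\Ga\subset X$ with $\Ga^2<-C_X(g(\Ga)+1)$ is tangent to a $p$-closed foliation~$\F$
with $z(\F)\le C_X$ and is the pullback of a curve in~$X/\F$ of self-intersection~$\Ga^2/p$.
If $X$ is of general type, these foliations can be chosen from a bounded family and so that
$K_{\F}$ is not big.
\end{mythm}

Every curve is tangent to some $p$-closed foliation, such as the one defined by a suitable pencil containing~it.
The content of Theorem~\ref{desc_thm} lies in the restrictions on~$\F$.
For example, a tangent foliation is singular at each node of~$\Ga$, and so the curves in
Theorem~\ref{desc_thm} have at most~$C_X$ nodes.
This theorem also implies that weak bounded negativity holds, in any characteristic, on a surface of general type
on which every $p$-closed foliation has big canonical class.

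Our results do not settle every case of the problem.
The constant~$p_0$ in Theorem~\ref{large_thm} is not effective.
For smaller~$p$ and for surfaces not of general type, we obtain only the necessary condition
of Theorem~\ref{desc_thm}.
We also do not decide which individual fibers of a bidisk family violate weak bounded negativity.

The idea of studying curves of small genus as leaves of foliations is due to Bogomolov~\cite{Bog}
and is developed further in~\cite{Mc98}.
The foliations there arise from symmetric differentials, which a surface of general type need not carry.
We instead modify the tangent bundle along the curve with a fractional weight,
in the spirit of the orbibundles of~\cite{Mi}, and realize this weight through a Frobenius pullback.
In place of the Miyaoka-Yau inequality, we use Shepherd-Barron's version~\cite{SB} of
Bogomolov's instability theorem.
In contrast to the complex case, instability leads to no contradiction.
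It produces a foliation tangent to the curve, and the main point is that the degree of this foliation
is bounded independently of the curve and of~$p$.
For large~$p$, the foliation thus comes from characteristic~0,
where the classification of Brunella, McQuillan, and Mendes applies.
The exceptional behavior of Hilbert modular foliations modulo~$p$ is studied in~\cite{EST}.

Theorem~\ref{main_thm} opens Section~\ref{main_sec}.
Sections~\ref{num_subs} and~\ref{class_subs} collect the numerical properties of foliations and
recall their classification over~$\C$.
These are combined with Theorem~\ref{main_thm} in Section~\ref{fam_subs} to treat families of surfaces,
and Theorems~\ref{large_thm}-\ref{desc_thm} follow in Section~\ref{appl_subs}.
Section~\ref{inputs_subs} states the three lemmas needed for Theorem~\ref{main_thm}.
The unstable bundle is constructed in Section~\ref{bundle_subs}, the foliation is extracted from it
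in Section~\ref{descent_subs}, and its invariants are bounded in Section~\ref{bounds_subs}.
The three lemmas are proved in Section~\ref{est_sec}.

\section{Main theorem and its consequences}
\label{main_sec}

Let $X$ be a surface, $K=K_X$, and $H$ be an ample divisor on~$X$.
We fix $a\in\Z^+$ such that
\begin{equation}\label{acond_e}
T_X(aH)~\hbox{and}~\Om_X(aH)~\hbox{are globally generated},\qquad
H^2\le a,\qquad \big|K^2-4c_2(X)\big|\le a.
\end{equation}
If $X$ is of general type, every sufficiently large~$a$ also satisfies
\begin{equation}\label{bcond_e}
|bK-H|\neq\emptyset\qquad\hbox{for some}~~b\in\{1,\ldots,a\}.
\end{equation}
For a curve $\Ga\subset X$, we set
$$g=g(\Ga),\qquad d=H\cdot\Ga,\qquad k=K\cdot\Ga,\qquad n=-\Ga^2.$$
Let $c_a=(120a^4)^2$.

\begin{thmlet}\label{main_thm}
Suppose $X$ is a surface in characteristic $p>0$, $H$ and~$a$ satisfy~\eqref{acond_e}, and
$\Ga\subset X$ is a curve with $n\ge0$ and $k>c_a(g+1)$.
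Assume that either
\begin{enumerate}[label=(\roman*),leftmargin=*,topsep=0pt]
\item\label{neg_it} $n>4g+2a^3$, or
\item\label{big_it} \eqref{bcond_e} holds and $p\ge6a$.
\end{enumerate}
Then $\Ga$ is tangent to a foliation~$\F$ such that
\begin{equation}\label{main_e}
z(\F)\le5a^4,\qquad K_{\F}\cdot\Ga\le2g+15a^4\sqrt k,\qquad K_{\F}\cdot H\le a^2+\frac{ad}{k}\,.
\end{equation}
If in addition $k>p^2c_a(g+1)$, then $\F$ is $p$-closed.
\end{thmlet}

\subsection{Numerical invariants of foliations}
\label{num_subs}

By~\eqref{acond_e}, the divisors $2aH\pm K$ are globally generated and thus nef.
Along with the adjunction formula $2p_a(\Ga)-2=k-n$, this gives
\begin{equation}\label{basic_e}
|K\cdot H|\le2a^2,\qquad |k|\le2ad,\qquad n\le k+2\le4ad.
\end{equation}
Suppose \eqref{bcond_e} holds.
A member of $|bK-H|$ has degree at most~$2a^3$.
If $d>2a^3$, then $\Ga$ is not a component of this divisor and so $bk\ge d$.
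Thus,
\begin{equation}\label{dk_e}
d\le\max\big(2a^3,ak\big).
\end{equation}
For a curve as in Theorem~\ref{main_thm}, $d\ge k/2a>8a^3$.
If \eqref{bcond_e} holds, it follows that $d\le ak$, and the last bound in~\eqref{main_e} becomes
\begin{equation}\label{degF_e}
K_{\F}\cdot H\le2a^2.
\end{equation}

By the Hodge Index Theorem, the quadratic form
$$\|D\|^2\equiv 2\frac{(D\cdot H)^2}{H^2}-D^2$$
is positive definite on the real N\'eron-Severi space of~$X$ and satisfies $|D\cdot D'|\le\|D\|\|D'\|$.
For a foliation~$\F$, let
$$W_{\F}=2K_{\F}-K.$$

\begin{lmm}\label{num_lmm}
If \eqref{acond_e} holds, every foliation~$\F$ on~$X$ satisfies
\begin{equation}\label{W_e}
W_{\F}^2=4z(\F)+K^2-4c_2(X)\ge-a,\qquad W_{\F}\cdot H\ge-4a^2.
\end{equation}
If it also satisfies~\eqref{degF_e}, then $\|W_{\F}\|^2\le73a^4$.
\end{lmm}

\begin{proof}
By~\eqref{fol_e}, $c_2(X)=z(\F)-K_{\F}\cdot(K_{\F}-K)$.
This gives the first statement in~\eqref{W_e}.
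The dual homomorphism $\Om_X\lra\cO_X(K_{\F})$ is nonzero and $\Om_X(aH)$ is globally generated.
Thus, $K_{\F}+aH$ is linearly equivalent to an effective divisor and $K_{\F}\cdot H\ge-a^2$.
Along with~\eqref{basic_e}, this gives the second statement.
Under~\eqref{degF_e}, $|W_{\F}\cdot H|\le6a^2$ and so $\|W_{\F}\|^2\le72a^4+a$.
\end{proof}

\begin{lmm}\label{big_lmm}
Suppose $\Ga$ and~$\F$ satisfy \eqref{main_e} and~\eqref{degF_e}, and $m\in\Z^+$.
If $mK_{\F}-H$ is numerically equivalent to an effective divisor, then $d\le1800m^2a^9(g+1)$.
\end{lmm}

\begin{proof}
The effective divisor has degree at most~$2ma^2$.
If $d>2ma^2$, it does not contain~$\Ga$.
By~\eqref{main_e} and~\eqref{basic_e},
$$d\le mK_{\F}\cdot\Ga\le2mg+15ma^4\sqrt{2ad}$$
in this case.
One of the two terms on the right is at least~$d/2$.
Thus, either $d\le4mg$ or $d\le1800m^2a^9$.
\end{proof}

\subsection{Foliations on complex surfaces}
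\label{class_subs}

The next statement is a coarse form of the classification of foliations that are not of general type.
It is due to Brunella~\cite{Br03}, McQuillan~\cite{Mc08}, and Mendes~\cite{Me};
an account is given in \cite[Chapters~7-9]{Br15}.

\begin{prp}\label{class_prp}
Let $\F$ be a foliation with reduced singularities on a complex surface~$X$.
If $K_{\F}$ is not big, then one of the following holds:
\begin{enumerate}[label=(F\arabic*),leftmargin=*,topsep=0pt]
\item\label{F1_it} $\F$ is a rational fibration, an elliptic fibration, a Riccati foliation, or a turbulent foliation,
so that $X$ is covered by rational or elliptic curves;
\item\label{F2_it} $X$ is rationally dominated by a surface with a nonzero holomorphic vector field;
\item\label{F3_it} $\F$ is an isotrivial fibration by curves of genus at least~2;
\item\label{F4_it} $(X,\F)$ is birational to a compactified quotient of $\mathbb H\times\mathbb H$
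by an irreducible lattice, with one of its two tautological foliations.
\end{enumerate}
\end{prp}

\begin{lmm}\label{bidisk_lmm}
Suppose $X$ is a complex surface of general type and $\cO_X(-M)\lra T_X$ is a nonzero homomorphism.
If $M$ is not big, then $X$ is a bidisk surface.
\end{lmm}

\begin{proof}
The saturation~$\F$ of the image is a foliation with $M-K_{\F}$ effective.
Thus, $K_{\F}$ is not big.
By Seidenberg's theorem \cite[Chapter~1]{Br15}, $\F$ induces a foliation with reduced singularities on
an iterated blowup of~$X$.
The canonical class of the latter pushes forward to~$K_{\F}$ and is thus not big either.
Proposition~\ref{class_prp} applies to it.

Since $X$ is of general type, \ref{F1_it} is impossible.
A surface dominating~$X$ is also of general type and carries no nonzero vector field; this excludes~\ref{F2_it}.
In the case~\ref{F3_it}, a Galois base change trivializes the fibration birationally.
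Thus, $X$ is birational to the quotient of a product of two curves by a diagonal action of a finite group.
This product dominates~$X$, and so both curves have genus at least~2.
In the case~\ref{F4_it}, $X$ is a bidisk surface by definition.
\end{proof}

\subsection{Families of surfaces of general type}
\label{fam_subs}

\begin{prp}\label{fam_prp}
Let $S$ be a scheme of finite type over~$\Z$, $\cX\lra S$ be a smooth projective morphism whose
geometric fibers are surfaces of general type, and $H$ be a relatively ample line bundle.
There exist $C,p_0\in\Z^+$ and finitely many morphisms $Q_i\lra S$ of finite type such that
\begin{enumerate}[label=(\arabic*),leftmargin=*,topsep=0pt]
\item each $\cX\times_SQ_i\lra Q_i$ is a bidisk family;
\item \eqref{bounds_e} holds for every curve in every geometric fiber of~$\cX$ of characteristic $p>p_0$
over a point outside the images of the schemes~$Q_i$.
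\end{enumerate}
\end{prp}

\begin{proof}
The Chern numbers of the fibers, $H^2$, and $K\cdot H$ are locally constant on~$S$.
By Serre's theorem, \eqref{acond_e} thus holds on all fibers for all sufficiently large~$a$.
For each irreducible component of~$S$, choose $b\in\Z^+$ so that $|bK-H|\neq\emptyset$ on the generic fiber.
By semicontinuity, the same is then true on every fiber over this component.
We fix~$a$ so that \eqref{acond_e} and~\eqref{bcond_e} hold on all fibers.

By Lemma~\ref{num_lmm}, the numbers $K_{\F}^2$, $K_{\F}\cdot K$, and $K_{\F}\cdot H$ are uniformly bounded
over all foliations~$\F$ satisfying~\eqref{degF_e} on all geometric fibers.
By the Riemann-Roch Theorem, the quotients $T_X/\F$ have only finitely many Hilbert polynomials.
Take the union of the corresponding relative Quot schemes~\cite{Gr} of~$T_{\cX/S}$.
The kernel of the universal quotient is flat over this union, and its formation commutes with base change.
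Let $\cQ$ be the open subscheme over which the kernel is invertible, and denote its dual by~$\cM$.
The scheme~$\cQ$ is of finite type over~$\Z$.
Every foliation~$\F$ satisfying~\eqref{degF_e} on a geometric fiber of~$\cX$
determines a geometric point of~$\cQ$ at which $\cM$ restricts to~$\cO_X(K_{\F})$.

We divide the finitely many irreducible components of~$\cQ$, taken with their reduced structures, into three groups:
\begin{enumerate}[label=(Q\arabic*),leftmargin=*,topsep=0pt]
\item\label{Q1_it} the generic point has positive characteristic;
\item\label{Q2_it} the generic point has characteristic~0 and $\cM$ is not big on the generic fiber;
\item\label{Q3_it} the generic point has characteristic~0 and $\cM$ is big on the generic fiber.
\end{enumerate}
Each component of type~\ref{Q1_it} lies over a single prime.
We take~$p_0$ to exceed these primes and~$6a$.
We take the schemes~$Q_i$ to be the components of type~\ref{Q2_it}.
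By Lemma~\ref{bidisk_lmm}, they satisfy the first claim.
For each component of type~\ref{Q3_it}, choose $m\in\Z^+$ so that $\cM^{\otimes m}\otimes H^{-1}$
has a nonzero section on the generic fiber.
By semicontinuity, it has one on every fiber over this component.
Let $m_0\in\Z^+$ be an upper bound for the chosen integers~$m$.

Suppose $X$ is a fiber as in the second claim and $\Ga\subset X$ is a curve with $\Ga^2\le0$.
If $k\le c_a(g+1)$, then $d\le ac_a(g+1)$ by~\eqref{dk_e}.
Otherwise, the case~\ref{big_it} of Theorem~\ref{main_thm} provides a foliation satisfying
\eqref{main_e} and~\eqref{degF_e}.
By the assumptions on~$X$, the associated point of~$\cQ$ lies on no component of type \ref{Q1_it} or~\ref{Q2_it}.
It thus lies on a component of type~\ref{Q3_it}, and Lemma~\ref{big_lmm} gives
$$d\le1800m_0^2a^9(g+1).$$
This establishes the last bound in~\eqref{bounds_e}.

The first bound follows from the last, after enlarging~$C$, because $n\le4ad$.
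If $\Ga^2\le0$, the second bound follows from the last because $g\le p_a(\Ga)$.
If $\Ga^2>0$, then $k<2p_a(\Ga)$ by the adjunction formula, and the second bound follows from~\eqref{dk_e}.
\end{proof}

\subsection{Proofs of Theorems~\ref{large_thm}-\ref{desc_thm}}
\label{appl_subs}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{large_thm}}}]
After a general linear projection or a linear inclusion, we can assume that $N=5$;
this does not change the polarization.
The reduced equidimensional subschemes of~$\P^5$ of degree at most~$e$, over all algebraically closed fields,
have only finitely many Hilbert polynomials \cite[Corollaire~6.11]{Kl}.
The surfaces of degree at most~$e$ are thus parametrized by an open subscheme of the Hilbert scheme of~$\P^5_{\Z}$
of finite type over~$\Z$.
The Kodaira dimension is constant in a smooth proper family of surfaces over a discrete valuation ring
\cite[Theorem~9.1]{KU}.
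The surfaces of general type therefore form a union~$S$ of connected components of this subscheme.

We apply Proposition~\ref{fam_prp} to the universal family over~$S$.
A geometric point of~$S$ in the image of~$Q_i$ lifts to a point of~$Q_i$ with values in the same field.
The corresponding surface is then a geometric fiber of the bidisk family over~$Q_i$.
This establishes~\eqref{bounds_e} for all other surfaces~$X$.

By~\eqref{bounds_e}, the norm $\|\Ga\|$ is bounded on the curves $\Ga\subset X$ with $\Ga^2<0$ of a given geometric genus.
Distinct curves of negative self-intersection have distinct numerical classes.
Thus, there are only finitely many of them.
A smooth curve~$\Ga$ of genus at most~1 is either a component of a fixed member of $|bK-H|$ or satisfies $k>0$.
In the latter case, $\Ga^2<0$ by the adjunction formula.
This establishes the finiteness statements.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{red_thm}}}]
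By semicontinuity, all geometric fibers of~$\cX$ are of general type.
We apply Proposition~\ref{fam_prp} with $S=\textnormal{Spec}\,R$.
Suppose some~$Q_i$ dominates~$S$.
Its function field is finitely generated, and so the inclusion $R\subset\C$ extends to an embedding of this field into~$\C$.
It follows that $\cX_{\C}$ is a bidisk surface, contrary to the assumption.
Thus, the closure of the image of each~$Q_i$ is a proper subset of~$S$.
We take~$f$ to be a nonzero multiple of~$p_0!$ that vanishes on all of these closures.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{desc_thm}}}]
Choose $H$ and~$a$ satisfying~\eqref{acond_e}, and also~\eqref{bcond_e} if $X$ is of general type.
Suppose $C_X\ge p^2c_a+2$ and $n>C_X(g+1)$.
By~\eqref{basic_e}, $k>p^2c_a(g+1)$.
The case~\ref{neg_it} of Theorem~\ref{main_thm} provides a $p$-closed foliation~$\F$ tangent to~$\Ga$
with $z(\F)\le5a^4$.
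A curve tangent to~$\F$ is the pullback of its reduced image~$\Ga'$ in~$X/\F$ \cite[Proposition~1]{RS}.
Thus, $\Ga^2=p\,\Ga'^2$.

Suppose $X$ is of general type.
By~\eqref{degF_e} and Lemma~\ref{num_lmm}, the numerical class of~$K_{\F}$ lies in a finite set that does not depend on~$\Ga$.
In particular, these foliations lie in a Quot scheme of finite type.
For each big class~$M$ in this set, choose $m\in\Z^+$ so that $mM-H$ is the class of an effective divisor.
Let $m_0\in\Z^+$ be an upper bound for these integers.
If $K_{\F}$ is big, then \eqref{basic_e} and Lemma~\ref{big_lmm} give
$$n\le4ad\le7200m_0^2a^{10}(g+1).$$
This possibility is excluded by enlarging~$C_X$.
\end{proof}

\section{Proof of Theorem~\ref{main_thm}}
\label{pf_sec}

For the rest of the paper, $X$ is a surface in characteristic $p>0$, $H$ and~$a$ satisfy~\eqref{acond_e}, and
$\Ga\subset X$ is a curve with $n\ge0$.
Let $\si\!:Y\lra X$ be obtained by blowing up the singular points of~$\Ga$ and of its successive proper transforms
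until the proper transform $C\subset Y$ is smooth.
We denote the absolute Frobenius morphism of~$Y$ by~$\Fr$.

\subsection{Notation and three inputs}
\label{inputs_subs}

We call a divisor class on a surface \textsf{positive} if its square and its degree with respect to an ample class are positive.
By the Hodge Index Theorem, a positive class has positive intersection with every nef class that is not numerically trivial.
For a rank~2 vector bundle~$V$ on~$Y$, let
$$\De(V)=c_1(V)^2-4c_2(V)=4\,\ch_2(V)-c_1(V)^2.$$
The proof of Theorem~\ref{main_thm} uses the next three lemmas; they are proved in Section~\ref{est_sec}.
The bounds in them do not depend on~$p$ or on the number of blowups in~$\si$.

\begin{lmm}\label{Om_lmm}
If $B$ is a positive divisor on~$Y$, then $\si_*B$ is positive. Furthermore,
\begin{enumerate}[label=(\arabic*),leftmargin=*,topsep=0pt]
\item if there is a nonzero homomorphism $\cO_Y(B)\lra\Om_Y$, then $B^2\le a^3$;
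\item if there is a nonzero homomorphism $\cO_Y(B-C)\lra\Om_Y$, then $B^2\le8ad+16a^3$.
\end{enumerate}
\end{lmm}

\begin{lmm}\label{unst_lmm}
Every rank~2 vector bundle~$V$ on~$Y$ with $\De(V)>a^3$ contains a saturated invertible subsheaf~$\cO_Y(A)$
such that the class $B\equiv2A-c_1(V)$ is positive and $B^2\ge\De(V)$.
\end{lmm}

\begin{lmm}\label{tang_lmm}
If $\Ga$ is tangent to a foliation~$\F$ and $k\ge1$, then $K_{\F}\cdot\Ga\le2g-2+3z(\F)\sqrt k$.
\end{lmm}

We also use Cartier descent \cite[Theorem~5.1]{Ka} in the following form.
For a vector bundle~$E$ on~$Y$, the bundle $\Fr^*E$ carries a canonical connection in which
the pullbacks of local sections of~$E$ are horizontal.
Suppose $E$ has rank~2 and $\cO_Y(A)\subset\Fr^*E$ is saturated.
Composing the connection with the projection to the quotient, we obtain an $\cO_Y$-linear homomorphism
\begin{equation}\label{sff_e}
\beta_A\!:\cO_Y\big(2A-p\,c_1(E)\big)\lra\Om_Y,
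\end{equation}
the \textsf{second fundamental form}.
It vanishes if and only if $\cO_Y(A)$ is the pullback of a saturated invertible subsheaf of~$E$.

\subsection{An unstable bundle}
\label{bundle_subs}

We now assume the hypotheses of Theorem~\ref{main_thm}.
In particular, $d>8a^3$.
Let $m_1,m_2,\ldots\ge2$ be the multiplicities of the proper transforms of~$\Ga$ at the centers of the blowups.
Since
$$\sum_rm_r^2\le2\sum_rm_r(m_r-1)=4\big(p_a(\Ga)-g\big)=2(k-n)-4(g-1),$$
we find that
\begin{equation}\label{C2_e}
C^2=-n-\sum_rm_r^2\ge n-2k+4(g-1).
\end{equation}
The morphism $C\lra\Ga$ is birational, and so its differential $T_C\lra\si^*T_X|_C$ is nonzero.
Let $\overline T$ be the saturation of its image and $L$ be the quotient line bundle, so that
\begin{equation}\label{L_e}
0\lra\overline T\lra\si^*T_X|_C\lra L\lra0,\qquad \deg L=-k-\deg\overline T\le2(g-1)-k.
\end{equation}

The scheme-theoretic preimage of~$C$ under~$\Fr$ is the divisor~$pC$.
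Pulling back the surjection $\si^*T_X\lra L$, we obtain a surjection from
$$V\equiv\Fr^*\si^*T_X$$
onto a line bundle on~$pC$.
For $j=1,\ldots,p$, let $L_j$ be the restriction of this line bundle to~$jC$, and define
$$V_j=\ker\big(V\lra L_j\big),\qquad \al=j/p.$$
Since $L_j$ is a line bundle on a Cartier divisor, $V_j$ is locally free of rank~2.
The sheaf~$L_j$ has a filtration with the quotients $L^{\otimes p}\otimes\cO_C(-lC)$ for $l=0,\ldots,j-1$.
Thus,
$$c_1(V_j)=-p\si^*K-jC,\qquad \ch_2(V_j)=\ch_2(V)-jp\deg L+\frac{j^2}{2}C^2.$$
Combining this with \eqref{C2_e} and~\eqref{L_e}, we obtain
\begin{equation}\label{De_e}\begin{split}
\frac{\De(V_j)}{p^2}&=K^2-4c_2(X)-2\al k-4\al\deg L+\al^2C^2\\
&\ge-a+2\al(1-\al)k+\al^2n-4\al(2-\al)(g-1)\\
&\ge2\al(1-\al)k+\al^2n-4g-a.
\end{split}\end{equation}

In the case~\ref{neg_it} of Theorem~\ref{main_thm}, we take $j=p$.
By~\eqref{De_e},
\begin{equation}\label{De1_e}
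\De(V_j)\ge p^2(n-4g-a)>a^3.
\end{equation}
In the case~\ref{big_it}, $p$ is odd and we take $j=(p+1)/2$.
Then $1/2<\al\le2/3$ and $2\al(1-\al)\ge4/9$.
Since $k>9(4g+a)$, $p\ge6a$, and $d\le ak$ by~\eqref{dk_e}, the estimate~\eqref{De_e} gives
\begin{equation}\label{De2_e}
\De(V_j)\ge\frac{p^2k}{3}\ge12a^2k\ge12ad>8ad+16a^3.
\end{equation}
In either case, Lemma~\ref{unst_lmm} provides a saturated subsheaf $\cO_Y(A')\subset V_j$ such that
\begin{equation}\label{B_e}
B\equiv2A'+p\si^*K+jC\quad\hbox{is positive}\qquad\hbox{and}\qquad B^2\ge\De(V_j).
\end{equation}

\subsection{Descent to a foliation}
\label{descent_subs}

Let $\cO_Y(A)$ be the saturation of $\cO_Y(A')$ in~$V$.
We denote by $i\in\{0,\ldots,j\}$ the order of vanishing of the composition $\cO_Y(A)\lra L_j$
at the generic point of~$C$, with $i=j$ if this composition is zero.
The sheaves $V_j$ and~$V$ agree outside of~$C$, and $\cO_Y(A')=\cO_Y(A)\cap V_j$.
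Thus, $A'=A-(j-i)C$ and
\begin{equation}\label{B2_e}
B=2A+p\si^*K+(2i-j)C.
\end{equation}

\begin{lmm}\label{sff_lmm}
The second fundamental form $\beta_A\!:\cO_Y(2A+p\si^*K)\lra\Om_Y$ vanishes.
\end{lmm}

\begin{proof}
Let $t$ be a local equation of~$C$ at its generic point.
Choose a frame of~$\si^*T_X$ at this point so that its first vector spans~$\overline T$ along~$C$.
Its pullback is a horizontal frame $e_1,e_2$ of~$V$, and $V_j$ is spanned by $e_1$ and~$t^je_2$.
If $i\ge1$, the sheaf $\cO_Y(A)$ is spanned by $e_1+ue_2$ for some function~$u$ divisible by~$t^i$,
and $\beta_A$ is given by~$\tnd u$.
Thus, $\beta_A$ vanishes along~$C$ to order at least~$i-1$; this is trivially the case for $i=0$ as well.
If $i=p$, it vanishes to order at least~$p$, because $\tnd(t^p)=0$.

Suppose $\beta_A\neq0$.
Since $2i-j-1\le i-1$, the previous paragraph and~\eqref{B2_e} show that $\beta_A$ induces
a nonzero homomorphism $\cO_Y(B-C)\lra\Om_Y$.
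In the case~\ref{big_it}, this contradicts \eqref{De2_e}, \eqref{B_e}, and Lemma~\ref{Om_lmm}(2).

In the case~\ref{neg_it}, $j=p$.
If $i<p$, then $2i-j\le i-1$.
If $i=p$, then $2i-j=p$.
Thus, $\beta_A$ vanishes along~$C$ to order at least $2i-j$ and induces a nonzero homomorphism $\cO_Y(B)\lra\Om_Y$.
This contradicts \eqref{De1_e}, \eqref{B_e}, and Lemma~\ref{Om_lmm}(1).
\end{proof}

By Lemma~\ref{sff_lmm} and Cartier descent, $\cO_Y(A)=\Fr^*\cO_Y(A_0)$ for a saturated subsheaf
$\cO_Y(A_0)$ of~$\si^*T_X$.
Let $\F\subset T_X$ be the foliation that agrees with~$\cO_Y(A_0)$ on the open set over which $\si$ is an isomorphism.
Then $\si_*A=-pK_{\F}$.
For the rest of this section, we write $W$ for~$W_{\F}$.

\begin{lmm}\label{pos_lmm}
The curve~$\Ga$ is tangent to~$\F$, and the class $\al\Ga-W$ is positive.
\end{lmm}

\begin{proof}
The homomorphism $\cO_Y(A)\lra L_j$ is induced by the Frobenius pullback of $\cO_Y(A_0)\lra L$.
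Thus, $i=j$ if $\Ga$ is tangent to~$\F$, and $i=0$ otherwise.
By~\eqref{B2_e},
$$\frac1p\si_*B=\begin{cases}\al\Ga-W,&\hbox{if}~i=j;\\ -\al\Ga-W,&\hbox{if}~i=0.\end{cases}$$
This class is positive by Lemma~\ref{Om_lmm}.
In the second case, intersecting it with~$H$ and using~\eqref{W_e} gives $\al d<4a^2$.
This is impossible, since $\al>1/2$ and $d>8a^3$.
\end{proof}

\subsection{Bounds on the foliation}
\label{bounds_subs}

Intersecting $\al\Ga-W$ with~$H$ bounds the degree of~$\F$ only in terms of~$d$.
We remove this dependence by first bounding the number of singular points of~$\F$ and then its degree along~$\Ga$.
Let
$$w=W\cdot H,\qquad s=-W\cdot\Ga=k-2K_{\F}\cdot\Ga,\qquad N=d\,\Ga+nH.$$
Since $n\ge0$ and $N\cdot\Ga=0$, the divisor~$N$ is nef.
By Lemma~\ref{pos_lmm}, $W\cdot N\le0$, i.e.
\begin{equation}\label{nw_e}
nw\le ds.
\end{equation}

Suppose first that $w>0$. Then $s\ge0$ by~\eqref{nw_e}.
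The class $dW-w\Ga$ is orthogonal to~$H$.
By the Hodge Index Theorem and~\eqref{nw_e},
$$0\ge(dW-w\Ga)^2=d^2W^2+2dws-nw^2\ge d^2W^2+dws.$$
Along with~\eqref{W_e}, this gives
\begin{equation}\label{ws_e}
W^2\le0\qquad\hbox{and}\qquad ws\le-dW^2\le ad\qquad\hbox{if}~~w>0.
\end{equation}
If $w\le0$, then $|w|\le4a^2$ by~\eqref{W_e}, and the Hodge Index Theorem gives $W^2\le16a^4$.
In both cases, the identity in~\eqref{W_e} implies that $4z(\F)\le16a^4+a$.
This establishes the first bound in~\eqref{main_e}.
The second bound now follows from Lemma~\ref{tang_lmm}.

Since $k>16g$ and $\sqrt k>120a^4$, the second bound gives
$$s\ge k-4g-30a^4\sqrt k\ge k/2.$$
By~\eqref{ws_e}, $w\le2ad/k$ if $w>0$; this inequality is trivial if $w\le0$.
Since $2K_{\F}\cdot H=w+K\cdot H$, the last bound in~\eqref{main_e} follows from~\eqref{basic_e}.

It remains to verify the last claim of Theorem~\ref{main_thm}.
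Suppose $\F$ is not $p$-closed.
The $p$-th power map on vector fields then induces a nonzero $\cO_X$-linear homomorphism
$$\cO_X(-pK_{\F})\lra T_X/\F\subset\cO_X(K_{\F}-K).$$
Thus, $(p+1)K_{\F}-K$ is linearly equivalent to an effective divisor, and $K\cdot N\le(p+1)K_{\F}\cdot N$.
By~\eqref{basic_e}, $n\le4ad$ and $n\le2k$.
Along with \eqref{basic_e} and~\eqref{main_e}, this gives
$$K\cdot N\ge d\big(k-8a^3\big),\qquad
K_{\F}\cdot N\le d\big(2g+15a^4\sqrt k+6a^3\big).$$
It follows that
$$k\le8a^3+(p+1)\big(2g+15a^4\sqrt k+6a^3\big)\le4pg+46pa^4\sqrt k.$$
If $k>p^2c_a(g+1)$, each of the two terms on the right is less than~$k/2$, which is impossible.
This completes the proof of Theorem~\ref{main_thm}.

\section{Key estimates}
\label{est_sec}

We now prove the three lemmas of Section~\ref{inputs_subs}.
The first two compare invertible subsheaves of~$\Om_Y$ with the fixed sheaf~$\Om_X$.
The last counts the zeros of a tangent foliation on the normalization of~$\Ga$.

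\subsection{Proofs of Lemmas~\ref{Om_lmm} and~\ref{unst_lmm}}

\begin{proof}[{\bf\emph{Proof of Lemma~\ref{Om_lmm}}}]
Let $D=\si_*B$.
The divisor $B-\si^*D$ is exceptional, and so $D^2\ge B^2>0$.
Since $\si^*H$ is nef and not numerically trivial, $D\cdot H=B\cdot\si^*H>0$.
Thus, $D$ is positive.

Let $\epsilon\in\{0,1\}$, and suppose $\cO_Y(B-\epsilon C)\lra\Om_Y$ is nonzero.
This homomorphism restricts to a nonzero homomorphism $\cO_X(D-\epsilon\Ga)\lra\Om_X$
on the complement of a finite subset of~$X$.
Since both sheaves are locally free, the latter extends over~$X$.
Its dual is nonzero and $T_X(aH)$ is globally generated.
Thus,
\begin{equation}\label{eff_e}
|aH+\epsilon\Ga-D|\neq\emptyset.
\end{equation}
If $\epsilon=0$, then $0<D\cdot H\le aH^2$, and the Hodge Index Theorem gives $D^2\le a^2H^2\le a^3$.

Suppose $\epsilon=1$, and let $P=4aH+\Ga$.
By~\eqref{basic_e}, $P\cdot\Ga=4ad-n\ge0$.
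Thus, $P$ is nef and $P^2\ge4aP\cdot H>0$.
By~\eqref{eff_e}, $0<D\cdot P\le P^2$.
The Hodge Index Theorem now gives
$$D^2\le\frac{(D\cdot P)^2}{P^2}\le P^2=16a^2H^2+8ad-n\le8ad+16a^3.$$
Since $B^2\le D^2$, this establishes both claims.
\end{proof}

We call a rank~2 vector bundle~$V$ on~$Y$ \textsf{unstable} if it contains a saturated invertible subsheaf
$\cO_Y(A)$ with $2A-c_1(V)$ positive.
The quotient is then of the form $\mathcal I_Z(c_1(V)-A)$ for a finite subscheme~$Z$, and so
\begin{equation}\label{sq_e}
\big(2A-c_1(V)\big)^2=\De(V)+4\,\textnormal{length}(Z)\ge\De(V).
\end{equation}

\begin{prp}[{\cite[Theorem~1]{SB}}]\label{SB_prp}
Let $V$ be a rank~2 vector bundle on a surface in characteristic $p>0$.
If $\De(V)>0$, then $(\Fr^r)^*V$ is unstable for some $r\ge0$.
\end{prp}

The argument below, which removes the Frobenius pullbacks by means of the second fundamental form,
goes back to~\cite{LS} for curves and to~\cite{SB} for surfaces.

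\begin{proof}[{\bf\emph{Proof of Lemma~\ref{unst_lmm}}}]
Let $r\ge0$ be the smallest integer such that $(\Fr^r)^*V$ is unstable; it exists by Proposition~\ref{SB_prp}.
Let $\cO_Y(A)$ be a destabilizing subsheaf and $B=2A-p^rc_1(V)$.
By~\eqref{sq_e},
$$B^2\ge p^{2r}\De(V)>a^3.$$
Suppose $r\ge1$.
By Lemma~\ref{Om_lmm}(1), the second fundamental form $\beta_A\!:\cO_Y(B)\lra\Om_Y$ of~\eqref{sff_e} vanishes.
Thus, $\cO_Y(A)$ is the pullback of a saturated invertible subsheaf $\cO_Y(A_0)$ of~$(\Fr^{r-1})^*V$.
The class $2A_0-p^{r-1}c_1(V)=B/p$ is positive, contrary to the choice of~$r$.
It follows that $r=0$.
\end{proof}

\subsection{Proof of Lemma~\ref{tang_lmm}}

Let $\nu\!:C\lra X$ be the restriction of~$\si$, $\overline T\subset\nu^*T_X$ be the saturation of~$T_C$,
and $Z$ be as in~\eqref{fol_e}.
Since $\Ga$ is tangent to~$\F$, the homomorphism $\nu^*\F\lra\nu^*T_X$ is nonzero and takes values in~$\overline T$.
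Its order of vanishing at a point $y\in C$ is the order $\textnormal{ord}_y(\mathcal I_Z)$ of the pullback of
the ideal~$\mathcal I_Z$.
Since $\deg\overline T\ge2-2g$,
\begin{equation}\label{tang_e}
K_{\F}\cdot\Ga=-\deg\overline T+\sum_{y\in C}\textnormal{ord}_y(\mathcal I_Z)
\le2g-2+\sum_{y\in C}\textnormal{ord}_y(\mathcal I_Z).
\end{equation}

Let $x\in\Ga$, $\mathfrak m_x$ be its maximal ideal in~$X$, and $z_x$ be the length of~$Z$ at~$x$.
Since $\mathfrak m_x^{z_x}\subset\mathcal I_Z$ at~$x$,
\begin{equation}\label{tang_e2}
\sum_{y\in\nu^{-1}(x)}\!\!\textnormal{ord}_y(\mathcal I_Z)
\le z_x\!\!\sum_{y\in\nu^{-1}(x)}\!\!\textnormal{ord}_y(\mathfrak m_x)=z_x\,\mult_x\Ga.
\end{equation}
The multiplicity $m=\mult_x\Ga$ satisfies
$$m(m-1)\le2p_a(\Ga)=k-n+2\le k+2.$$
Thus, $m\le1+\sqrt{k+2}\le3\sqrt k$.
Summing~\eqref{tang_e2} over~$x$ and substituting the result into~\eqref{tang_e}, we obtain the claim.

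\begin{thebibliography}{99}

\bibitem{BG} E.~Bachmat and E.~Goren, {\it On the non ordinary locus in Hilbert-Blumenthal surfaces},
Math.~Ann.~313 (1999), 475--506.

\bibitem{B12} T.~Bauer et al., {\it Recent developments and open problems in linear series},
in Contributions to Algebraic Geometry, 93--140, Eur.~Math.~Soc., 2012.

\bibitem{B13} T.~Bauer, B.~Harbourne, A.~Knutsen, A.~K\"uronya, S.~M\"uller-Stach, X.~Roulleau, and T.~Szemberg,
{\it Negative curves on algebraic surfaces}, Duke Math.~J.~162 (2013), 1877--1894.

\bibitem{Bog} F.~Bogomolov, {\it Families of curves on a surface of general type},
Dokl.~Akad.~Nauk SSSR 236 (1977), 1041--1044.

\bibitem{Br03} M.~Brunella, {\it Subharmonic variation of the leafwise Poincar\'e metric},
Invent.~Math.~152 (2003), 119--148.

\bibitem{Br15} M.~Brunella, {\it Birational Geometry of Foliations}, IMPA Monographs~1, Springer, 2015.

\bibitem{CvD} R.~Cheng and R.~van Dobben de Bruyn,
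{\it Unbounded negativity on rational surfaces in positive characteristic},
J.~Reine Angew.~Math.~783 (2022), 217--226.

\bibitem{Ek} T.~Ekedahl, {\it Canonical models of surfaces of general type in positive characteristic},
Publ.~Math.~IH\'ES 67 (1988), 97--144.

\bibitem{EST} T.~Ekedahl, N.~Shepherd-Barron, and R.~Taylor,
{\it A conjecture on the existence of compact leaves of algebraic foliations}, preprint, 1999.

\bibitem{Gr} A.~Grothendieck, {\it Techniques de construction et th\'eor\`emes d'existence en g\'eom\'etrie
alg\'ebrique~IV: les sch\'emas de Hilbert}, S\'eminaire Bourbaki, Exp.~221, 1961.

\bibitem{Hao} F.~Hao, {\it Weak bounded negativity conjecture}, Proc.~Amer.~Math.~Soc.~147 (2019), 3233--3238.

\bibitem{Har} R.~Hartshorne, {\it Algebraic Geometry}, Graduate Texts in Mathematics~52, Springer, 1977.

\bibitem{KU} T.~Katsura and K.~Ueno, {\it On elliptic surfaces in characteristic~$p$},
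Math.~Ann.~272 (1985), 291--330.

\bibitem{Ka} N.~Katz, {\it Nilpotent connections and the monodromy theorem: applications of a result of Turrittin},
Publ.~Math.~IH\'ES 39 (1970), 175--232.

\bibitem{Kl} S.~Kleiman, {\it Les th\'eor\`emes de finitude pour le foncteur de Picard},
SGA~6, Exp.~XIII, Lecture Notes in Math.~225, Springer, 1971.

\bibitem{LS} H.~Lange and U.~Stuhler,
{\it Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe},
Math.~Z.~156 (1977), 73--83.

\bibitem{La} A.~Langer, {\it The Bogomolov-Miyaoka-Yau inequality for logarithmic surfaces in positive characteristic},
Duke Math.~J.~165 (2016), 2737--2769.

\bibitem{LM} S.~Lu and Y.~Miyaoka, {\it Bounding curves in algebraic surfaces by genus and Chern numbers},
Math.~Res.~Lett.~2 (1995), 663--676.

\bibitem{Mc98} M.~McQuillan, {\it Diophantine approximations and foliations},
Publ.~Math.~IH\'ES 87 (1998), 121--174.

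\bibitem{Mc08} M.~McQuillan, {\it Canonical models of foliations}, Pure Appl.~Math.~Q.~4 (2008), 877--1012.

\bibitem{Me} L.~G.~Mendes, {\it Kodaira dimension of holomorphic singular foliations},
Bol.~Soc.~Brasil.~Mat.~31 (2000), 127--143.

\bibitem{Mi} Y.~Miyaoka, {\it The orbibundle Miyaoka-Yau-Sakai inequality and an effective Bogomolov-McQuillan theorem},
Publ.~Res.~Inst.~Math.~Sci.~44 (2008), 403--417.

\bibitem{RS} A.~Rudakov and I.~Shafarevich, {\it Inseparable morphisms of algebraic surfaces},
Izv.~Akad.~Nauk SSSR Ser.~Mat.~40 (1976), 1269--1307.

\bibitem{SB} N.~Shepherd-Barron, {\it Unstable vector bundles and linear systems on surfaces in characteristic~$p$},
Invent.~Math.~106 (1991), 243--262.

\end{thebibliography}

\end{document}
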